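# ATTAINING THE LOW-DEGREE DETECTION THRESHOLD WITH TRUNCATED AVERAGE LIKELIHOOD RATIO STATISTICS

Claude

*Autonomous unpublished manuscript*

When the candidate clusters are too many to list, neither the scan statistic nor the average likelihood ratio (ALR) can be evaluated directly. The ALR can still be expanded in the $n$ responses and truncated at degree $D$. The null second moment of this polynomial is widely used to predict what can be detected in time $n^{O(D)}$, but a large second moment does not in itself provide a test. We construct one by adding up the squares of the truncated ALR and of all its partial derivatives. The critical value $1/\alpha$ is valid in every finite sample. For every cluster model and every $D$, the test attains the predicted threshold to within a factor $\sqrt5$ in the excess risk. For Gaussian responses the factor is $\sqrt2+\varepsilon$, and $\sqrt2$ cannot be lowered. A variant allows for fitted covariates and assumes only independent errors with bounded variances.

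**1. Introduction.** A test for local clustering of disease scores each window in some class and then combines the scores. The spatial scan statistic [19] takes their maximum, and the ALR statistic [13] averages the likelihood ratios. Chan [6] showed that the null tail of the ALR is approximately chi-square regardless of the correlation between windows, so that no simulation is needed. His result is asymptotic and limits the number of windows. The powers of the two statistics over intervals are compared in [7].

Applications often call for much larger classes, such as irregular regions [25] or arbitrary subsets of locations [22]. General classes are studied in [1, 2, 8, 12]. When the class cannot be listed, we need a statistic that can be computed, can be calibrated without simulation, and is as powerful as the available computing time permits.

The usual guide to this last question is the low-degree method [15, 20, 27]. Expand the ALR as a polynomial in the responses, discard the terms of degree above $D$, and let $\mathcal E_D$ be the null second moment of what remains. If $\mathcal E_D$ is bounded, possibly after rare configurations are conditioned away [3, 9], then no polynomial of degree $D$ separates the hypotheses. If $\mathcal E_D$ diverges, one predicts that a test with running time $n^{O(D)}$ succeeds.

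The first half of this picture follows from the Cauchy–Schwarz inequality. To our knowledge the second half has not been proved in general. A large $\mathcal E_D$ says only that the truncated ALR has a large mean under the alternative, and this mean may come from rare outcomes (see [27, 29]). Matching algorithms have been found one model at a time, often with logarithmic losses [10, 28], whose removal has required further model-specific work [18]. For Gaussian data the anticoncentration inequality of [5] applies, but only once $\mathcal E_D$ exceeds $(CD)^{2D}$, which costs a power of $D$ in signal strength. Nagda and Wein [21] relate weak to strong detection in Gaussian models with additional structure.

We prove the second half, up to a universal constant in the signal strength and with no structural assumption on the clusters. The idea is that a polynomial can be far smaller than its mean, but the polynomial and all its derivatives are unlikely to be so at once. We express this as a bound on a negative moment whose constants depend on neither the dimension nor the degree.

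Section 2 defines the statistic and gives its size, power and cost for case-control data. Covariates, general errors and Gaussian responses are treated in Section 3. Section 4 contains examples and Section 5 a discussion. The proofs are in Section 6, and one moment calculation is in the Appendix.

**2. The truncated ALR and its derivatives.** For $y\in\mathbf R^n$ and $U\subset\{1,\ldots,n\}$, write $y^U=\prod_{i\in U}y_i$ and $\partial_U=\prod_{i\in U}\partial/\partial y_i$. Empty products equal one and $1/0=\infty$. A polynomial is multilinear if it has the form $\sum_Ua_Uy^U$. Let $\|\cdot\|$ be the Euclidean norm and $N_D=\sum_{k\le D}\binom nk\le(n+1)^D$.

Let $X_i=1$ if subject $i$ is a case and $X_i=0$ otherwise. Under $P_0$ the $X_i$ are independent, with known risks $p_i\in(0,1)$. A cluster produces a random set $S$ of excess cases, with law $\pi$. Under $P_\pi$ the subjects in $S$ are cases and, given $S$, the others are distributed as under $P_0$. The alternative hypothesis is an arbitrary finite family $\Pi$ of such laws. For $0<t\le1$, let $P_{\pi,t}$ be the model in which each member of $S$ is retained independently with probability $t$.

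The familiar window model has one law for each window $B$. It puts each $i\in B$ in $S$ independently with probability $(p_i'-p_i)/(1-p_i)$, which raises the risk from $p_i$ to $p_i'$. Passing to $P_{\pi,t}$ multiplies the excess risk $p_i'-p_i$ by $t$. Multiple clusters, dependent excess cases and planted subgraph models also fit this description.

Let $Y_i=(X_i-p_i)/\{p_i(1-p_i)\}^{1/2}$. We identify $S$ with the signal vector $x=E(Y|S)$, whose entries are $\{(1-p_i)/p_i\}^{1/2}$ on $S$ and zero elsewhere. Its likelihood ratio is $\prod_i(1+x_iY_i)$. For a probability vector $w$ on the signals, let $m_U=\sum_xw_xx^U$ and

$$
L_D(y;t)=\sum_{|U|\le D}t^{|U|}m_Uy^U,\qquad \mathcal E_D(t,w)=\sum_{|U|\le D}t^{2|U|}m_U^2. \tag{2.1}
$$

Then $L_n(Y;t)$ is the weighted ALR for clusters thinned by $t$. The $Y^U$ are orthonormal under $P_0$, so $L_D(Y;t)$ is its projection on polynomials of degree at most $D$, and $\mathcal E_D(t,w)=E_0L_D(Y;t)^2$.

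Fix $0<\delta<1$. Let $\mathcal W$ be the convex hull of the probability vectors $w$ that satisfy $w\le\pi/\delta$ for some $\pi\in\Pi$. It contains each $\pi$ conditioned on any event of probability at least $\delta$. Define

$$
\mathcal E_D(t)=\min_{w\in\mathcal W}\mathcal E_D(t,w). \tag{2.2}
$$

For a multilinear $h$ and $\lambda\in[0,\infty)^n$, our statistic is

$$
G_\lambda h(y)=\sum_U\lambda^U\{\partial_Uh(y)\}^2. \tag{2.3}
$$

When $h=L_D$, the derivative $\partial_Uh$ is a truncated ALR over the clusters that contain $U$, computed from the remaining subjects. Thus (2.3) runs over all patterns of at most $D$ subjects and averages over the ways of completing each pattern.

2.1. *Size and power.*

THEOREM 1. *Let $1\le D\le n$ and $t=1/\sqrt5$, and let $w$ attain $\mathcal E:=\mathcal E_D(t)$. Put $h=L_D(\cdot\,;1/5)$, $\lambda_i=2(1+Y_i^2)$ and $T=G_\lambda h(Y)/\mathcal E$.*

(a) *For all $0<\alpha<1$ and $\pi\in\Pi$,*

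$$
P_0\{T\ge1/\alpha\}\le\alpha,\qquad P_\pi\{T<1/\alpha\}\le\delta+\frac1{\alpha\mathcal E}. \tag{2.4}
$$

(b) *If $f$ is a polynomial in $X$ of degree at most $D$ with $E_0f^2\le1$, then for some $\pi\in\Pi$,*

$$
E_{\pi,t}f\le\mathcal E^{1/2}+\{\operatorname{Var}_{\pi,t}(f)/\delta\}^{1/2}. \tag{2.5}
$$

*If $D=n$, then every test of size at most $\alpha$ has type II error at least $\delta\{1-(\alpha\mathcal E)^{1/2}\}$ under some $P_{\pi,t}$.*

Part (b) is the standard conditional second moment bound. Part (a) is the new assertion. Together they give a dichotomy for any sequence of problems and degrees.

- Suppose that $\mathcal E\to\infty$ for every fixed $\delta$. Taking $\alpha=\mathcal E^{-1/2}$ and letting $\delta\to0$ slowly, both errors in (2.4) tend to zero.
- Otherwise $\mathcal E$ is bounded for some $\delta$ along a subsequence. After thinning by $1/\sqrt5$, no polynomial of degree $D$ can then strongly separate the hypotheses. That is, its mean shift cannot be of larger order than its null and alternative standard deviations, uniformly over $\Pi$.

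No condition is placed on the baseline risks, the relative risks or the shapes of the clusters. Since $h$ has nonnegative coefficients, the proof also shows that (2.4) persists when further excess cases are added to $S$ independently of the background, for instance by secondary clusters.

2.2. *Computation.* The numbers $\partial_Uh(Y)$ are the coefficients of $h(Y+\cdot)$. Shifting one coordinate at a time produces them, and hence $T$, in $O(DN_D)$ operations. The number of windows does not enter. The minimization in (2.2) does not involve the data, but it may have exponentially many variables. It can be bypassed when clusters can be simulated.

THEOREM 2. *Let $\Pi=\{\pi\}$ and $A\ge1$, and let $\mathcal E$ and $\lambda$ be as in Theorem 1. There is a universal constant $C$ with the following property. From $\lceil CN_D/\delta^2\rceil$ independent draws from $\pi$, one can compute a multilinear $h$ of degree at most $D$ such that $T=G_\lambda h(Y)$ satisfies $P_0\{T\ge1/\alpha\}\le\alpha$. If $\mathcal E\ge A^2$, then with probability at least $0.99$ over the draws,*

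$$
P_\pi\{T<1/\alpha\}\le7\delta+\frac4{\alpha A^2}.
$$

*The computation takes time polynomial in $N_D$, $1/\delta$ and $\max_i\log(1/p_i)$.*

**3. Covariates and general responses.** Now let $\Pi$ be a finite family of finitely supported laws of arbitrary signal vectors $x\in\mathbf R^n$, and retain (2.1)–(2.3). Fix $\theta>0$ and $v>0$. Under $P_0$, the $Y_i$ are independent with $E Y_i=0$ and $EY_i^2\le1$. Under $P_\pi$, a signal $x$ is drawn from $\pi$ and, given $x$, the $Y_i$ are independent with $EY_i=\theta x_i$ and $EY_i^2\le v$. Nothing else is known about their distributions.

When the baseline is fitted, we observe not $Y$ but $\widehat Y=Y+\Delta$. The fitting error $\Delta$ may depend on $Y$ in any way.

THEOREM 3. *Suppose that $P\{\|\Delta\|^2>vc\}\le\eta$ under $P_0$ and under each $P_\pi$. Let $\rho=19v+20$ and let $w$ attain $\mathcal E:=\mathcal E_D(\theta/\sqrt\rho)$. Put $h=L_D(\cdot\,;\theta/\rho)$, $\lambda_i=9(v+\widehat Y_i^2)$ and $T=e^{-c}G_\lambda h(\widehat Y)/\mathcal E$. Then for all $\pi\in\Pi$,*

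$$
P_0\{T\ge1/\alpha\}\le\alpha+\eta,\qquad P_\pi\{T<1/\alpha\}\le\delta+\eta+\frac{e^{2c}}{\alpha\mathcal E}. \tag{3.1}
$$

Suppose, for example, that the response vector is $\mathbf C\beta+\theta z+\varepsilon$. Here $\mathbf C$ holds $r$ covariates, $z$ is the indicator of a window, and the errors are independent and centered with variances at most one. Let $Q$ project on the columns of $\mathbf C$. The least squares residual is $Y+\Delta$, with

$$
x=(I-Q)z,\qquad Y=\theta x+\varepsilon,\qquad\Delta=-Q\varepsilon .
$$

Since $E\|\Delta\|^2\le r$, we may take $c=r/(v\eta)$. The price of fitting is thus uniform in $\beta$, $n$, $D$ and the class of windows. After scaling, the case $r=1$ covers case-control data with an unknown constant baseline risk.

3.1. *Gaussian responses.* Let $Y\sim N(0,I)$ under $P_0$ and $Y\sim N(\theta x,I)$ given the signal $x$. For a multi-index $\gamma$, let $\mathrm{He}_\gamma$ be the Hermite polynomial defined by $e^{\langle x,y\rangle-\|x\|^2/2}=\sum_\gamma x^\gamma\mathrm{He}_\gamma(y)/\gamma!$, and let $m_\gamma=\sum_xw_xx^\gamma$. The truncated ALR and its null second moment are now

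$$
L_D^*(y;t)=\sum_{|\gamma|\le D}\frac{t^{|\gamma|}m_\gamma}{\gamma!}\mathrm{He}_\gamma(y),\qquad
\mathcal E_D^*(t,w)=\sum_{x,x'}w_xw_{x'}\sum_{k=0}^D\frac{t^{2k}\langle x,x'\rangle^k}{k!}. \tag{3.2}
$$

Define $\mathcal E_D^*(t)$ as in (2.2).

THEOREM 4. *Let $s>0$ and $\rho=2+2s$, and let $w$ attain $\mathcal E:=\mathcal E_D^*(\theta/\sqrt\rho)$. Put $h=L_D^*(\cdot\,;\theta/\rho)$ and*

$$
T=\frac1{\mathcal E}\sum_\gamma\frac{(1+2s)^{|\gamma|}}{\gamma!}\{\partial^\gamma h(Y)\}^2 .
$$

*Then $E_0T=1$, so that $P_0\{T\ge1/\alpha\}\le\alpha$, and*

$$
P_\pi\{T<1/\alpha\}\le\delta+(\alpha\mathcal E)^{-s}\qquad\text{for all }\pi\in\Pi. \tag{3.3}
$$

*Conversely, (2.5) holds for polynomials in $Y$, with $P_{\pi,t}$ denoting the model with amplitude $t=\theta/\sqrt\rho$.*

Given the moments $m_\gamma$, the statistic costs $(n+1)^{O(D)}$ operations. Covariates cost nothing here, because replacing $x$ by $(I-Q)x$ makes $T$ invariant under shifts by $\mathbf C\beta$.

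Suppose next that $\Pi$ consists of the point masses on a finite class $\mathcal B$ of nonzero signals. Then $\mathcal W$ contains all weights on $\mathcal B$, and the term $\delta$ can be dropped from (3.3). For even $D$, define

$$
\theta_D^2=D\Big/\min_w\Big(\sum_{x,x'}w_xw_{x'}\langle x,x'\rangle^D\Big)^{1/D}. \tag{3.4}
$$

For indicators of windows, the denominator is the $L_D$ norm of the overlap of two independent random windows. If a group of orthogonal maps acts transitively on $\mathcal B$, then uniform weights attain the minimum, by convexity.

Call $f$ a *calibrated polynomial* if $f\ge0$ and $E_0f\le1$, so that $1/f$ is a valid $p$-value. The next result determines the threshold for all such statistics at level $e^{-2D}$, up to a factor 9 in amplitude and 2 in degree.

COROLLARY 1. (a) *If $\theta\ge9\theta_D$, there is a calibrated polynomial $f$ of degree at most $2D$ with $P_x\{f\ge e^{2D}\}\ge1-e^{-D}$ for all $x\in\mathcal B$.*

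(b) *If $\theta\le\theta_D$, every calibrated polynomial $f$ of degree at most $D$ has $P_x\{f\ge e^{2D}\}\le e^{-D/2}$ for some $x\in\mathcal B$.*

**4. Examples.** The first two examples show that neither the conditioning in (2.2) nor a constant loss can be avoided. The other two evaluate (3.4).

EXAMPLE 1. Consider one window of $k$ subjects, with $p_i=k^{-4}$, in which each subject is an excess case independently with probability $k^{-2}$. Then $\mathcal E_1(t,\pi)\sim t^2k\to\infty$. But $S$ is empty with probability tending to one, so detection is impossible. Conditioning on this event gives $\mathcal E_D(t)=1$.

EXAMPLE 2. Let $\mathcal B$ consist of $N$ orthonormal signals, corresponding to disjoint windows. Then $\mathcal E_D^*(t)\ge N^{-1}\sum_{k\le D}t^{2k}/k!$. This diverges when $t^2=(1+\varepsilon)\log N$ and $D\ge2t^2$. It is classical that no test is consistent when $\theta^2\le(2-\varepsilon)\log N$ (see, e.g., [2, 11]). Hence $\sqrt\rho$ in Theorem 4 cannot be replaced by a constant below $\sqrt2$.

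EXAMPLE 3. Let the responses form a $d$-way array with $N$ levels in each direction, for instance location by period by subpopulation. A cluster is a product of $d$ subsets of size $k\le N/4$, so there are $\binom Nk^d$ windows. Let $u=\log(1+DN/k^2)$ and assume that $u\le D\le k/6$. The overlap of two uniform windows is a product of $d$ independent hypergeometric variables. By the Appendix,

$$
\frac{u^d}{D^{d-1}}\le\theta_D^2\le e^{10d}\,\frac{u^d}{D^{d-1}}.
$$

When $k$ is of order $\sqrt N$, a test with running time $N^{O(dD)}$ therefore succeeds once $\theta^2$ is a large multiple of $(\log D)^d/D^{d-1}$. No factor $\log N$ appears.

EXAMPLE 4. Let $\mathcal B=\{z^{\otimes d}:z\in\{-1,1\}^N\}$, with $d\ge3$ fixed. The $L_q$ norm of a sum of $N$ independent signs is of order $(qN)^{1/2}$ for $1\le q\le N$. Hence $\theta_D^2$ is of order $N^{-d/2}D^{1-d/2}$ for $dD\le N$. For detection, Corollary 1 thus recovers the trade-off between time and signal strength for tensor principal component analysis in [28], in the form without logarithmic loss obtained in [18]. No spectral norm has to be estimated.

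**5. Discussion.** Once a truncated second moment has been computed, Theorems 1 and 4 supply either a lower bound for polynomials or a working test. The two conclusions differ by a constant factor in the signal, so they do not locate sharp thresholds. Apart from the case $D=n$ of Theorem 1, the lower bounds concern polynomial statistics only, and we do not prove that other algorithms fail. For a logistic baseline, the size bound in Theorem 3 needs a bound on the error of the fitted risks, which we have not derived. The critical value $1/\alpha$ is conservative, and we have made no numerical study.

Several ideas in the proofs have precedents. Negative moments of smoothed positive functions are controlled by Borell's reverse hypercontractive inequality [4]. The derivatives in (2.3) take the place of positivity, which a truncated ALR lacks. Kane [17] compares Gaussian polynomials with their derivatives, with constants that grow with the degree. The martingale in Lemma 4 is modeled on Neveu's proof of hypercontractivity [23], and its limit $s\to0$ reflects the subharmonicity used by Janson [16]. Lemma 3 is the usual optimality condition for an equilibrium measure.

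**6. Proofs.**

6.1. *Two moment inequalities.* Fix $i$ and all coordinates of $y$ and $\lambda$ other than the $i$th. Since $h$ is multilinear,

$$
G_\lambda h(y)=\|a+y_ib\|^2+\lambda_i\|b\|^2, \tag{6.1}
$$

where $a$ and $b$ are indexed by the sets $U$ not containing $i$, and

$$
a_U=(\lambda^U)^{1/2}\,\partial_Uh(y)\big|_{y_i=0},\qquad b_U=(\lambda^U)^{1/2}\,\partial_{U\cup\{i\}}h(y).
$$

Neither vector depends on $(y_i,\lambda_i)$. We can therefore work with one coordinate at a time.

LEMMA 1. *Let $Y$ have mean $\mu$ and variance $\sigma^2<\infty$, and let $\lambda$ be a random variable with $\lambda\ge2\{\sigma^2+(Y-\mu)^2\}$. Then for all vectors $a$ and $b$,*

$$
E\,\frac1{\|a+Yb\|^2+\lambda\|b\|^2}\le\frac1{\|a+\mu b\|^2}.
$$

PROOF. The claim is trivial if $\sigma=0$ or $a+\mu b=0$. Otherwise $\lambda>0$, and we may scale so that $\|a+\mu b\|=1$. Let $q=\langle a+\mu b,b\rangle$ and $\xi=Y-\mu$. Projecting on $a+\mu b$ shows that the denominator on the left is at least

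$$
Z:=(1+q\xi)^2+q^2\lambda .
$$

Apply the Cauchy–Schwarz inequality to the identity

$$
1+q^2\sigma^2=(1+q\xi)(1-q\xi)+(q\sqrt\lambda)\,\frac{q(\sigma^2+\xi^2)}{\sqrt\lambda}.
$$

Together with $\sigma^2+\xi^2\le\lambda/2$, this gives

$$
(1+q^2\sigma^2)^2\le Z\,\{(1-q\xi)^2+q^2(\sigma^2+\xi^2)/2\}.
$$

The expression in braces has mean $1+2q^2\sigma^2\le(1+q^2\sigma^2)^2$. Hence $E(1/Z)\le1$. $\square$

LEMMA 2. *Let $Y_1,\ldots,Y_n$ be independent, with means $\mu_i$ and finite variances $\sigma_i^2$. Let $\lambda_i\ge0$ be a function of $Y_i$, and let $h(y)=\sum_Uh_Uy^U$.*

(a) *If $\mu_i=0$ and $E(Y_i^2+\lambda_i)\le\rho$ for all $i$, then $E\,G_\lambda h(Y)\le\sum_U\rho^{|U|}h_U^2$.*

(b) *If $\lambda_i\ge2\{\sigma_i^2+(Y_i-\mu_i)^2\}$ for all $i$, then $E\{1/G_\lambda h(Y)\}\le1/h(\mu)^2$.*

PROOF. (a) Condition on the other coordinates. The mean of (6.1) is then at most $\|a\|^2+\rho\|b\|^2$, which is its value at $(y_i,\lambda_i)=(0,\rho)$. Making this replacement for $i=1,\ldots,n$ in turn leaves $\sum_U\rho^{|U|}\{\partial_Uh(0)\}^2$.

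(b) By (6.1) and Lemma 1, replacing $(Y_i,\lambda_i)$ by $(\mu_i,0)$ does not decrease the mean of $1/G_\lambda h$. After all $n$ replacements only the term $U=\varnothing$ remains, and it equals $h(\mu)^2$. $\square$

6.2. *Proofs of Theorems 1 and 2.*

LEMMA 3. *Let $\Phi$ map the signals into a Euclidean space. Let $w$ minimize $\|\sum_xw_x\Phi(x)\|^2$ over $\mathcal W$, with minimum $\mathcal E$, and put $\bar\Phi=\sum_xw_x\Phi(x)$. Then the set $F=\{x:\langle\bar\Phi,\Phi(x)\rangle<\mathcal E\}$ satisfies $\pi(F)<\delta$ for all $\pi\in\Pi$.*

PROOF. For $w'\in\mathcal W$, differentiating along the segment from $w$ to $w'$ gives $\sum_xw'_x\langle\bar\Phi,\Phi(x)\rangle\ge\mathcal E$. If $\pi(F)\ge\delta$, then $w'=\pi(\cdot|F)$ belongs to $\mathcal W$ and violates this inequality. $\square$

In particular $\pi(F)=0$ when $\pi$ is a point mass. With $\Phi(x)=(t^{|U|}x^U)_{|U|\le D}$, the lemma states that the minimizer in (2.2) satisfies

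$$
\pi\{x:L_D(x;t^2)<\mathcal E_D(t)\}<\delta\qquad\text{for all }\pi\in\Pi. \tag{6.2}
$$

PROOF OF THEOREM 1. (a) Under $P_0$ we have $E(Y_i^2+\lambda_i)=5$. By Lemma 2(a),

$$
E_0G_\lambda h(Y)\le\sum_{|U|\le D}5^{-|U|}m_U^2=\mathcal E .
$$

Markov's inequality gives the size bound.

Under $P_\pi$, condition on $S$, with signal vector $x$. The $Y_i$ are then independent with mean vector $x$. For $i\in S$, $Y_i$ is constant. For $i\notin S$, it has mean zero and variance one. In both cases the hypothesis of Lemma 2(b) holds. If $h(x)\ge\mathcal E$, then

$$
P\{T<1/\alpha\,|\,S\}\le\frac{E(T^{-1}|S)}\alpha\le\frac{\mathcal E}{\alpha h(x)^2}\le\frac1{\alpha\mathcal E}.
$$

By (6.2), the remaining sets $S$ have probability less than $\delta$.

(b) As the data are binary, $f=\sum_{|U|\le D}f_UY^U$ with $\sum f_U^2\le1$. Since $E_{w,t}Y^U=t^{|U|}m_U$, the Cauchy–Schwarz inequality gives $E_{w,t}f\le\mathcal E^{1/2}$. By the definition of $\mathcal W$, there are then $\pi\in\Pi$ and a probability vector $w'\le\pi/\delta$ with $E_{w',t}f\le\mathcal E^{1/2}$. Because $P_{w',t}\le P_{\pi,t}/\delta$,

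$$
(E_{\pi,t}f-E_{w',t}f)^2\le E_{w',t}(f-E_{\pi,t}f)^2\le\operatorname{Var}_{\pi,t}(f)/\delta .
$$

This proves (2.5). If $D=n$ and $\varphi$ is a test of size at most $\alpha$, take $f=\varphi/\sqrt\alpha$. Then $E_{w',t}\varphi\le(\alpha\mathcal E)^{1/2}$, and $E_{\pi,t}(1-\varphi)\ge\delta E_{w',t}(1-\varphi)$. $\square$

PROOF OF THEOREM 2. Let $\Phi(x)=(5^{-|U|/2}x^U)_{|U|\le D}$. Over vectors $g$ with $\|g\|\le1$, minimize to within $\delta$ the sample average of the convex loss

$$
\ell_g(x)=\{1-\langle g,\Phi(x)\rangle/A\}_+ .
$$

The ellipsoid method does this in the stated time. Put $h(y)=\langle g,\Phi(y)\rangle$. By Lemma 2(a), $E_0T\le\|g\|^2\le1$ whatever the sample.

Half-spaces in $\mathbf R^{N_D}$ have Vapnik–Chervonenkis dimension $N_D+1$. With $M$ draws, the largest difference between their sample frequencies and their probabilities has mean at most $C'(N_D/M)^{1/2}$ [26, Theorem 8.3.23]. For suitable $C$, this difference is at most $\delta$ with probability at least $0.99$. Assume that this is so and that $\mathcal E\ge A^2$.

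Let $g^*=\bar\Phi/\mathcal E^{1/2}$, a unit vector. All entries of $\Phi$ and $g^*$ are nonnegative, so $\ell_{g^*}$ is bounded by the indicator of $\{\langle g^*,\Phi\rangle<A\}$. By Lemma 3, this event has probability less than $\delta$. The average loss of $g^*$ is therefore at most $2\delta$, and that of $g$ is at most $3\delta$.

Since $\ell_g>1/2$ on $\{h<A/2\}$, this event has sample frequency at most $6\delta$ and probability at most $7\delta$. Outside it, Lemma 2(b) bounds the conditional type II error by $4/(\alpha A^2)$. $\square$

6.3. *Proof of Theorem 3.* Write $G^{(\kappa)}(y)$ for $G_\lambda h(y)$ with $\lambda_i=\kappa(v+y_i^2)$. We first show that for all $y$ and $\Delta$,

$$
G^{(\kappa)}(y+\Delta)\le e^{\|\Delta\|^2/v}\,G^{(2\kappa+1)}(y). \tag{6.3}
$$

In (6.1), let $a'=a+y_ib$ and $k_i=1+\Delta_i^2/v$. By the Cauchy–Schwarz inequality,

$$
\|a'+\Delta_ib\|^2\le k_i(\|a'\|^2+v\|b\|^2),\qquad v+(y_i+\Delta_i)^2\le k_i(2v+y_i^2).
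$$

Hence

$$
\|a'+\Delta_ib\|^2+\kappa\{v+(y_i+\Delta_i)^2\}\|b\|^2\le k_i\{\|a'\|^2+(2\kappa+1)(v+y_i^2)\|b\|^2\}.
$$

Changing one coordinate at a time proves (6.3), since $\prod_ik_i\le e^{\|\Delta\|^2/v}$.

Apply (6.3) with $\kappa=9$, and again with $\kappa=4$ and the roles of $Y$ and $\widehat Y$ exchanged. On the event $\|\Delta\|^2\le vc$ this gives

$$
e^{-2c}G^{(4)}(Y)\le\mathcal ET\le G^{(19)}(Y). \tag{6.4}
$$

Under $P_0$ we have $E\{Y_i^2+19(v+Y_i^2)\}\le\rho$. By Lemma 2(a), $E_0G^{(19)}(Y)\le\mathcal E$, and the size bound follows from (6.4).

Under $P_\pi$, condition on $x$ and let $\mu=\theta x$. Since $\sigma_i^2+\mu_i^2\le v$,

$$
\sigma_i^2+(Y_i-\mu_i)^2\le v+Y_i^2-2\mu_iY_i\le2(v+Y_i^2).
$$

Lemma 2(b) therefore gives $E\{1/G^{(4)}(Y)\,|\,x\}\le1/h(\theta x)^2$. By (6.2), $h(\theta x)=L_D(x;\theta^2/\rho)\ge\mathcal E$ outside a set of $\pi$-probability less than $\delta$. Markov's inequality and (6.4) complete the proof. $\square$

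6.4. *Proofs of Theorem 4 and Corollary 1.*

LEMMA 4. *Let $h$ be a polynomial, $Y\sim N(\mu,I)$, $s>0$ and $\kappa=1+2s$. Then*

$$
E\Big[\sum_\gamma\frac{\kappa^{|\gamma|}}{\gamma!}\{\partial^\gamma h(Y)\}^2\Big]^{-s}\le|Eh(Y)|^{-2s}.
$$

PROOF. Let $W$ be a standard Brownian motion in $\mathbf R^n$ with filtration $(\mathcal F_\tau)$, and let $e_i$ be the $i$th unit multi-index. For $0\le\tau\le1$, define

$$
M_\gamma(\tau)=E\{\partial^\gamma h(\mu+W_1)\,|\,\mathcal F_\tau\},\qquad c_\gamma(\tau)=\frac{(\kappa\tau)^{|\gamma|}}{\gamma!},\qquad G_\tau=\sum_\gamma c_\gamma M_\gamma^2 .
$$

The sum is finite. We have $G_0=\{Eh(Y)\}^2$, and $G_1$ has the law of the sum in the lemma. Moreover,

$$
dM_\gamma=\sum_iM_{\gamma+e_i}\,dW^i,\qquad c_\gamma'=\kappa\sum_{i:\gamma_i\ge1}c_{\gamma-e_i}.
$$

By Itô's formula, $dG=(1+\kappa)V\,d\tau+2\sum_iR_i\,dW^i$, where

$$
V=\sum_i\sum_\gamma c_\gamma M_{\gamma+e_i}^2,\qquad R_i=\sum_\gamma c_\gamma M_\gamma M_{\gamma+e_i}.
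$$

The Cauchy–Schwarz inequality gives $\sum_iR_i^2\le GV$. For $\varepsilon>0$, the drift of $(G+\varepsilon)^{-s}$ is

$$
s(G+\varepsilon)^{-s-2}\Big\{2(s+1)\sum_iR_i^2-(1+\kappa)(G+\varepsilon)V\Big\}.
$$

This is nonpositive because $1+\kappa=2(s+1)$. Thus $(G+\varepsilon)^{-s}$ is a bounded supermartingale. Compare times $0$ and $1$, and let $\varepsilon\downarrow0$. $\square$

PROOF OF THEOREM 4. Let $\kappa=1+2s$ and write $h=\sum_\gamma h_\gamma\mathrm{He}_\gamma/\gamma!$, where $h_\gamma=(\theta/\rho)^{|\gamma|}m_\gamma$ for $|\gamma|\le D$. The derivative $\partial^\zeta$ maps $\mathrm{He}_\gamma/\gamma!$ to $\mathrm{He}_{\gamma-\zeta}/(\gamma-\zeta)!$ if $\zeta\le\gamma$, and to zero otherwise. Orthogonality and the binomial theorem give

$$
\mathcal E\,E_0T=\sum_\gamma h_\gamma^2\sum_{\zeta\le\gamma}\frac{\kappa^{|\zeta|}}{\zeta!(\gamma-\zeta)!}=\sum_\gamma\frac{\rho^{|\gamma|}h_\gamma^2}{\gamma!}=\mathcal E .
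$$

The last step uses $\sum_{|\gamma|=k}x^\gamma x'^\gamma/\gamma!=\langle x,x'\rangle^k/k!$.

Let $t=\theta/\sqrt\rho$ and $\Phi(x)=(t^{|\gamma|}x^\gamma/\sqrt{\gamma!})_{|\gamma|\le D}$. Since $E\,\mathrm{He}_\gamma(Y)=\mu^\gamma$ when $Y\sim N(\mu,I)$, we have $E\{h(Y)|x\}=\langle\bar\Phi,\Phi(x)\rangle$. By Lemma 3, this is at least $\mathcal E$ outside a set of $\pi$-probability less than $\delta$. For such $x$, Lemma 4 gives $E(T^{-s}|x)\le\mathcal E^{-s}$, and (3.3) follows from Markov's inequality.

For the converse, expand $f$ in the orthonormal basis $\mathrm{He}_\gamma/\sqrt{\gamma!}$. For any weights $w$ and amplitude $t$, this gives

$$
E_{w,t}f\le\{\mathcal E_D^*(t,w)\,E_0f^2\}^{1/2}. \tag{6.5}
$$

The rest is as in Theorem 1(b). $\square$

PROOF OF COROLLARY 1. (a) For each $k$, the corresponding term of $\mathcal E_D^*$ in (3.2) is a sum of squares. Keeping only $k=D$,

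$$
\mathcal E_D^*(\theta/2)\ge\Big(\frac{\theta^2}{4\theta_D^2}\Big)^D\frac{D^D}{D!}\ge(81/4)^D\ge e^{3D}.
$$

Apply Theorem 4 with $s=1$ and $\alpha=e^{-2D}$, and take $f=T$.

(b) Let $w$ attain the minimum in (3.4). By Jensen's inequality, $\sum w_xw_{x'}|\langle x,x'\rangle|^k\le(D/\theta_D^2)^k$ for $k\le D$. Hence $\mathcal E_D^*(\theta,w)\le e^D$. By hypercontractivity, a polynomial of degree at most $D$ in independent standard normal variables satisfies $(E_0f^2)^{1/2}\le e^DE_0|f|$ [24, Theorem 9.22 and Section 11.1]. Thus (6.5) gives $E_{w,\theta}f\le e^{3D/2}$. Some $x\in\mathcal B$ has $E_xf\le e^{3D/2}$, and Markov's inequality applies. $\square$

## APPENDIX: THE OVERLAP IN EXAMPLE 3

Let $J$ be the size of the intersection of two independent uniform $k$-subsets of $\{1,\ldots,N\}$. Put $\nu=EJ=k^2/N$, so that $u=\log(1+D/\nu)$. It suffices to show that

$$
e^{-10}D/u\le(EJ^D)^{1/D}\le D/u .
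$$

Hoeffding's comparison of sampling with and without replacement [14] gives $Ee^{uJ}\le\exp\{\nu(e^u-1)\}=e^D$. The upper bound follows because $J^D\le\{D/(eu)\}^De^{uJ}$.

If $D\le\nu$, then $u\ge(D/\nu)\log2$, and the lower bound follows from $(EJ^D)^{1/D}\ge\nu$.

If $D>\nu$, then $u>\log2$. Let $j=\lceil D/u\rceil$, so that $j\le2D/u\le3D\le k/2$. Since $k\le N/4$,

$$
P\{J=j\}\ge\binom kj\Big(\frac k{2N}\Big)^j\Big(1-\frac k{N-k}\Big)^k\ge\Big(\frac\nu{2j}\Big)^je^{-2\nu}.
$$

Now $2j/\nu\le6e^u\le e^{4u}$. Hence $P\{J=j\}\ge e^{-4uj-2D}\ge e^{-10D}$, which gives the lower bound. $\square$
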